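# Truly Subquadratic Shortest Paths on Nonconvex Polyhedral Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding shortest paths on a polyhedral surface is a classical problem of computational geometry. On a convex surface with $n$ triangles it takes $O(n\log n)$ time. On a nonconvex surface, even a terrain, the best established bound is the $O(n^2)$ of Chen and Han from 1990. We ask whether quadratic time is necessary, and show that it is not.

Our results hold for surfaces of constant genus, with no assumption on angles, edge lengths or general position:

- The exact distances from a source to all vertices can be computed deterministically in $O(n^{13/7+\varepsilon})$ time, for every $\varepsilon>0$.
- The distances between all pairs of vertices can be computed in $\tilde O(n^{14/5})$ time.

We adapt a method from graph diameter algorithms: cut the input at a small interface, and turn the choice of the best crossing point into a geometric query.

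## 1 Introduction

A polyhedral surface is glued from flat triangles in $\mathbb R^3$. The distance between two of its points is the length of a shortest curve joining them on the surface. These distances are a basic primitive in terrain analysis, graphics and motion planning, and exact algorithms go back to Sharir and Schorr [19].

For a surface with $n$ triangles, Mitchell, Mount and Papadimitriou [14] compute the distances from one source in $O(n^2\log n)$ time, and Chen and Han [7] do so in $O(n^2)$ time. The answer consists of only $O(n)$ numbers, which suggests the following question.

> *Can exact shortest paths on a nonconvex polyhedral surface be computed in $O(n^{2-\delta})$ time for some $\delta>0$?*

**Barriers.** The shortest paths from a source to the vertices may cross edges $\Theta(n^2)$ times in total, and both algorithms pay for every crossing. Schreiber and Sharir [17] avoid this cost on convex surfaces. Schreiber [16] extends their method to "realistic" surfaces, such as terrains of bounded slope. Both works use a subdivision of the surrounding space that depends on these geometric assumptions.

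Kapoor [10] announced an $O(n\log^2 n)$ bound for general surfaces in a 1999 extended abstract. Schreiber and Sharir [17] discuss that proposal and the details missing from it. We know of no complete version, and we follow them in regarding $O(n^2)$ as the best established bound.

**Our result.** We answer the question positively. Throughout, $S$ is a connected orientable surface of $n$ triangles, without self-intersections, of constant genus and with a constant number of boundary components. This includes all terrains and all polyhedra homeomorphic to a sphere. We use the real RAM, with unit-cost computation of roots of constant-degree polynomials. The notation $\tilde O$ hides polylogarithmic factors.

**Theorem 1.1.** *For every $\varepsilon>0$, there is a deterministic algorithm that computes the exact distances from a point $s\in S$ to all vertices of $S$ in $O(n^{13/7+\varepsilon})$ time.*

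| Surface | Answer | Time | Reference |
|---|---|---|---|
| convex | exact | $O(n\log n)$ | [17] |
| realistic | exact | $O(n\log n)$ | [16] |
| nonconvex | $(7+\varepsilon)$-approximate | $\tilde O(n^{5/3})$ | [20] |
| nonconvex | exact | $O(n^2)$ | [7] |
| nonconvex, constant genus | exact | $O(n^{13/7+\varepsilon})$ | Theorem 1.1 |

*Table 1: Bounds for shortest paths on a surface.*

### 1.1 A continuum of portals

Our starting point is the eccentricity algorithm of Abboud, Vassilevska Williams and Wang [1] for graphs of small treewidth, which builds on Cabello and Knauer [6]. They cut the graph at a few *portals* and describe a source by its vector of distances to them. Deciding which portal is best for a source and a target then becomes a range query. The dimension of the query grows with the number of portals.

On a surface, every point of a cut edge is a portal, so this looks hopeless. However, shortest paths arrive at an edge in *beams* of straight rays. The distances along a beam are described by a weight and one point in the plane. Choosing the best portal for a beam and a target is therefore a query in dimension two.

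We use this query to move $k$ beams across a disk of $r$ triangles in $\tilde O(k+r)$ time. This is our main contribution. A shortest path makes only $O(n/\sqrt r)$ passages through such disks, and the number of beams can be kept at $O(n)$. Paying for the preprocessing gives the theorem.

**Related work.** We borrow several other ideas. The rule that keeps the number of beams linear is Chen and Han's "one angle, one split" [7]. Bellman–Ford rounds over pieces, with the boundary split into blocks whose optimal paths do not cross, come from planar graph algorithms [8, 12]. Cutting a piece along a shortest path between holes appears in [15], and expensive preprocessing of small pieces appears in Cabello's diameter algorithm [5]. Edgelets were used for convex polytopes in [2].

Varadarajan and Agarwal [20] used separators on a surface to obtain the approximation in Table 1. Approximation schemes such as [4] achieve factor $1+\varepsilon$, in time that also depends on the shapes of the triangles.

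### 1.2 Extensions

The preprocessing does not depend on the source. With many sources we can afford larger disks, and we improve on the $O(n^3)$ cost of running [7] from every vertex.

**Theorem 1.2.** *The distances between all pairs of vertices of $S$ can be computed in $\tilde O(n^{14/5})$ time.*

We do not obtain near-linear time, and we do not treat surfaces of unbounded genus.

## 2 A Subquadratic Algorithm

Chen and Han advance $O(n)$ beams by one triangle per round, for $n$ rounds. We advance them by a whole disk per round. This section gives the algorithm, assuming three lemmas that are proved later.

We make $s$ a vertex and write $d(q)$ for the distance from $s$ to $q$. Two facts hold on $S$ and on every piece that we cut from it.

- **(F1)** A shortest path is straight, after unfolding, at every point that is not a vertex.
- **(F2)** A shortest path meets each closed triangle in a single segment or point, if at all. Indeed, a segment is the only shortest curve between its ends in $\mathbb R^3$.

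**Beams.** A *sleeve* is the sequence of edges crossed by a walk through adjacent triangles that never immediately recrosses an edge. A *beam* consists of:

- a vertex $u$, its *apex*;
- a *weight* $\omega$, which is the length of some path from $s$ to $u$;
- a sleeve whose first edge is opposite $u$ in some triangle.

Its *rays* are the straight paths from $u$ that cross the interiors of these edges in order and end on the last one. We only keep beams that have a ray. The ends of the rays form an open interval, the *window*.

Unfolding the sleeve places $u$ at a point $p$ of the plane. The ray ending at $x$ has *value* $\omega+|px|$. It is *tight* if this value is $d(x)$.

**Lemma 2.1 (after [7]).** *Let $B$ be a set of beams on a surface with $m$ triangles. Suppose that beams with the same apex have the same weight, and that no sleeve among them is a prefix of another. Then we can discard beams that have no tight ray so that at most $6m$ remain. This takes $\tilde O(|B|)$ time if the longest common prefix of two beams, with its unfolding, can be found in $\tilde O(1)$ time.*

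*Proof.* Put the sleeves into tries, one for each vertex and incident triangle. A node is a beam about to enter a triangle $f$ through an edge $e$. If it has two children, call it a *fork at $(e,f)$*. One ray of a fork, when prolonged, hits the vertex $v$ of $f$ opposite $e$.

Consider two forks $\beta,\beta'$ at $(e,f)$ with $\omega'+|p'v|\le\omega+|pv|$. Their rays reach $v$ from different directions, because tracing a direction back from $v$ determines the apex and the sleeve. Say that the ray of $\beta'$ crosses $e$ to the left of the ray of $\beta$.

Let $\rho$ be a ray of $\beta$ that, when prolonged, passes left of $v$ and leaves $f$ at $y$. The rays between $\rho$ and $pv$ sweep a flat triangle $pyv$, which contains no vertices except $p$ and $v$. Traced back from $v$, the ray of $\beta'$ enters this triangle. It therefore crosses $\rho$ at a point $q$ before it meets its apex, and
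$$\omega'+|p'q|\;\le\;\omega+|pv|-|qv|\;<\;\omega+|pq|.$$
So no beam in the left subtree of $\beta$ has a tight ray.

For each $(e,f)$, select a fork minimizing $\omega+|pv|$. Delete one subtree of every other fork there, as above. At most $3m$ roots and $3m$ forks remain, hence at most $6m$ leaves. The forks are found by sorting $B$ lexicographically and taking common prefixes of neighbors. ∎

**Disks.** The next lemma is proved in Appendix A.

**Lemma 2.2.** *Let $r\le\sqrt n$. In $\tilde O(nr^2)$ time we can refine $S$ to $O(n)$ triangles and cut it along edges into disks of $O(r)$ triangles each, with the following property. Any two vertices are joined by a shortest path that consists of $M=O(n/\sqrt r)$ or fewer legs, each lying in one disk. Every junction between legs is on the boundaries of their disks. It is either a vertex or a point where the path crosses an edge.*

A *portal edge* is a boundary edge of a disk that is not on $\partial S$. The algorithm maintains beams that end on portal edges. It also maintains a *label* $D(v)$ for each vertex on the boundary of a disk. A label is $\infty$ or the length of a path from $s$.

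Let $y$ be a junction of a shortest path $\pi$ from $s$. We say that the beams and labels *reach* $y$ in the following cases.

- If $y$ is a vertex, we require $D(y)=d(y)$.
- Otherwise, let $u$ be the last vertex of $\pi$ before $y$. We require the beam with apex $u$ and weight $d(u)$ whose sleeve follows $\pi$ up to $y$.

**Lemma 2.3.** *A disk $Q$ with $r$ triangles can be preprocessed in $O(r^{4+\varepsilon})$ time for the following operation, which takes $\tilde O(k+r)$ time. The input is $k$ beams about to enter $Q$, and the labels on $\partial Q$. The output is new labels and new beams ending on $\partial Q$. Each new beam uses one precomputed sleeve of $Q$, either to extend an input beam or to start from a vertex. If a shortest path from $s$ has a leg in $Q$ from junction $x$ to junction $y$, and the input reaches $x$, then the output reaches $y$.*

**Lemma 2.4.** *The same preprocessing supports two more operations.*

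*(a) If $s$ is an interior vertex of $Q$, then in $\tilde O(r)$ time we obtain labels and $O(r)$ beams that reach the first junction of every shortest path from $s$.*

*(b) Given $K$ beams entering $Q$ and the labels, in $\tilde O(K+r^3)$ time we obtain an upper bound on $d(v)$ for every vertex $v$ of $Q$. It is exact if some shortest path to $v$ has its last leg in $Q$, and that leg starts at $s$ or at a reached junction.*

**Algorithm 1.**

1. Initialize the labels and a set $B_1$ of beams by Lemma 2.4(a). If $s$ is on the boundary of a disk, instead set $D(s)=0$ and $B_1=\emptyset$, and regard $s$ as a junction.
2. For $j=1,\dots,M$:
   - Apply Lemma 2.3 to every disk, using $B_j$ and the current labels. Keep the smaller of each old and new label.
   - Collect the output beams that end on portal edges. Remove duplicates, members of $B_1\cup\dots\cup B_j$, and beams whose weight is not the least for their apex.
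   - Apply Lemma 2.1 to the remaining beams, obtaining $B_{j+1}$.
3. Apply Lemma 2.4(b) to every disk, using all the sets $B_j$. Return the least bound found for each vertex.

**Reminder of Theorems 1.1 and 1.2.** *Single-source distances take $O(n^{13/7+\varepsilon})$ time, and all-pairs distances take $\tilde O(n^{14/5})$ time.*

*Proof.* We first check the hypotheses of Lemma 2.1. A precomputed sleeve has portal edges only at its ends. So a proper prefix of a new beam that ends on a portal edge is one of its ancestors. That prefix belongs to an earlier $B_i$ and has been removed.

We store a beam as a pointer to its parent and a precomputed sleeve. Jump pointers on the parents, together with a trie of the precomputed sleeves, give common prefixes and their unfoldings in $\tilde O(1)$ time.

Now fix a path from Lemma 2.2. We claim that its $j$th junction is reached by the input of some round $i\le j$. This follows by induction from Lemma 2.3. The beam that reaches a junction has a tight ray and the least possible weight, so it can only be removed for having appeared before. By Lemma 2.4(b), all returned distances are exact.

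Each $B_j$ has $O(n)$ beams, so a round takes $\tilde O(n)$ time. Preprocessing takes $O(nr^{3+\varepsilon})$ time, and each source then costs $\tilde O(n^2/\sqrt r+nr^2)$. Choose $r=n^{2/7}$ for one source and $r=n^{2/5}$ for all sources. ∎

The paths themselves can be recovered by recording how each weight and label was obtained.

## 3 Preprocessing a Disk

Fix a disk $Q$ with $r$ triangles, and let $d_Q$ be distance within it. We tabulate the shortest paths from $O(r^2)$ special points. We then turn each table into a structure that finds the best portal for a beam.

**Canonical paths.** Number the open cells of $Q$ (vertices, edges and triangles), and give cell $i$ the toll $2^i$. Among the shortest paths between two points, call the one whose cells have the least total toll *canonical*.

This path is unique. By (F2), two cells met by a shortest path are incident only if they are consecutive on it. So the set of cells determines their order, and (F1) then determines the path. Tolls add along a shortest path, so subpaths of canonical paths are canonical. Therefore:

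- **(F3)** Two canonical paths intersect in a connected set.

**Tails.** Consider a shortest path that ends at a non-vertex point of $\partial Q$. Its *tail* is the part after its last vertex, or the whole path if it has no vertex. The first point of the tail is its *origin*.

The *type* of a tail is its sleeve, together with the vertex or boundary edge containing its origin. Tails that run along their final edge have two additional types, one per direction.

**Lemma 3.1.** *Consider shortest paths ending at distinct non-vertex points of $\partial Q$. Suppose that whenever two tails share a point other than a common origin, they run along an edge in the same direction. Then there are $O(r)$ types, and the tails of each type are consecutive along $\partial Q$.*

*Proof.* The claim for tails along edges is immediate. Follow the other tails backwards from $\partial Q$, and put their types into a trie.

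Two tails with a common prefix bound a strip without vertices, whose sides no tail can cross. So any tail that begins between them has the same prefix, which proves that types are consecutive. The same holds for any tail that crosses the last edge of the prefix between them, in the same direction.

Hence the trie nodes that enter a triangle through a given edge occupy disjoint intervals of that edge. In order along the edge, the tails first leave the triangle to the left, then stop at the opposite vertex, then leave to the right. At most two of these nodes can branch. The trie therefore has $O(r)$ leaves. ∎

The hypothesis holds for shortest paths from a common source. Otherwise, following one path to the shared point and continuing along the other would contradict (F1).

Thus the canonical paths from a point $t$ divide $\partial Q$ into $O(r)$ points and intervals of constant type. We call this the *map* of $t$. On each interval, $d_Q(t,x)=w+|zx|$ for a constant $w$ and an unfolded origin $z$.

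**Targets and edgelets.** The *targets* are the vertices of $Q$ and the breakpoints of their maps. There are $O(r^2)$ of them. An *edgelet* is an open interval of $\partial Q$ between consecutive targets.

Draw an edgelet $J$ horizontally, with $Q$ above it. For each vertex $v$, the canonical paths from the points of $J$ to $v$ begin with segments of a single type. Call a vertex $z$ *direct* for $J$ if its paths are single vertex-free segments that do not run along the boundary.

These segments sweep a flat triangle $\Delta(z)$ with base $J$. Its interior contains no vertex and no point of $\partial Q$. By continuity, its two sides are shortest paths. Two direct vertices never lie in the same direction from a point of $J$. So their left-to-right order $z_1,\dots,z_m$ is the same throughout $J$.

For $0\le i\le m$, color a vertex *left* if its canonical paths from $J$ start leftwards along the edge or towards one of $z_1,\dots,z_i$. Color the other vertices *right*. Start at the edge of $J$, and repeatedly cross the other two-colored edge of the current triangle until $\partial Q$ is reached. The reverse of this sequence is a sleeve $\sigma(J,i)$.

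**Lemma 3.2.** *In $\tilde O(r^4)$ time we can compute the maps of all targets, their distances to all vertices, and the ordered direct vertices of all edgelets. In the same time we can store the sleeves $\sigma(J,i)$ and the sleeves of the first and last segments of all paths in the maps. A beam can then be started or extended along a stored sleeve in $O(\log r)$ time.*

The proof is in Appendix B. The next lemma is our counterpart of the range query in [1].

**Lemma 3.3.** *After $O(r^{4+\varepsilon})$ preprocessing, the following query takes $O(\log^2r)$ time. Given a target $t$, a closed interval $I$ of a boundary edge, and a point $p$ unfolded beyond that edge, find $x\in I$ minimizing $|px|+d_Q(x,t)$.*

*Proof.* For an interval $W$ of the map of $t$, define
$$h_W(p)=\min_{x\in\overline W}\bigl(|px|+|xz|+w\bigr).$$
The minimizer is the point where $pz$ meets the line of the edge, clamped to $\overline W$. So $h_W$ consists of three algebraic patches of constant degree.

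The lower envelope of $m$ such bivariate functions can be built in $O(m^{2+\varepsilon})$ time, with point location in $O(\log m)$ time [3]. Build a balanced tree over the intervals on each edge, and store this envelope at every node. The interval $I$ consists of $O(\log r)$ nodes and at most two partial intervals, which we evaluate directly. The preprocessing cost is $O(r^{2+\varepsilon})$ per target. ∎

Once $x$ is known, the map of $t$ gives the type and direction with which the canonical path from $x$ arrives at $t$.

## 4 Crossing a Disk in Near-Linear Time

We now prove Lemma 2.3. A single beam may split into many inside $Q$, and we cannot afford to list these parts. Instead, we find optimal paths to a few targets and use them as walls that other useful paths cannot cross. Stage 1 searches along the boundary. Stage 2 searches among the direct vertices of an edgelet.

**Rows.** On each boundary edge, take the lower envelope of the values of the input beams on their open windows. Two distinct value functions cross at most twice. So the envelopes have $\tilde O(k)$ parts, each an open interval or a point, and take $\tilde O(k)$ time to compute [18].

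The closure of a part, with the value function of its beam, is a *row*. Each boundary vertex with a finite label is also a row. Every point lies in $O(1)$ rows, and every row value is the length of a path from $s$.

**Blocks.** Recursively halve the sequence of boundary edges. Each split into closed arcs $X,Y$ gives two *blocks*, $(X,Y)$ and $(Y,X)$. A *level* consists of the blocks of one depth with the same order of halves. There are $O(\log r)$ levels, and the arcs of a level are edge-disjoint. Any two boundary points that are not interior to the same edge lie in $X$ and $Y$, respectively, for some block.

Fix a block in which $X$ contains a row. Draw $Y$ at the bottom and $X$ at the top, both ordered from left to right. Let $\mathrm{val}(x)$ be the least value at $x$ of a row in $X$, and put
$$F(q)=\min_{x\in X}\bigl(\mathrm{val}(x)+d_Q(x,q)\bigr)\;\ge\; d(q).$$
A path attaining this minimum is *optimal*. Prefixes of optimal paths are optimal.

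To *probe* a target over an interval of $X$ means to find its best starting point in that interval. By Lemma 3.3, this costs $\tilde O(1)$ per row meeting the interval.

**Exits.** A non-vertex point $y\in Y$ is an *exit* if $F(y)=d(y)$ and some shortest path from $s$ crosses out of $Q$ at $y$. Trace that path back from $y$ until it meets a vertex or $\partial Q$. Call the resulting segment $\lambda_y$, and call its other end the origin.

**Lemma 4.1.** *Every optimal path to an exit $y$ ends with $\lambda_y$. An optimal path through a point of $\lambda_y$ other than its origin arrives there along $\lambda_y$.*

*Proof.* Take an optimal path to $y$. Precede it by a path from $s$ that realizes its starting value, and continue it along the shortest path that crosses out at $y$. The result is a shortest path on $S$. By (F1), it contains $\lambda_y$.

For the second claim, an optimal path to a point of $\lambda_y$, followed by the rest of $\lambda_y$, is optimal for $y$. ∎

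We will compute $F$ at the vertices of $Y$ and *report* every exit $y$, in the following sense.

- If the origin of $\lambda_y$ is a vertex $z$, we output the beam with apex $z$, weight $F(z)=d(z)$, and the sleeve of $\lambda_y$.
- Otherwise, we extend the beam of every row containing the origin along the sleeve of $\lambda_y$.

Extra beams do no harm. An extension that does not fit its beam, or has no ray, is skipped.

### 4.1 Searching the boundary

When we probe $y\in Y$ and find the starting point $x_y$, we call the canonical path from $x_y$ to $y$ a *wall*.

Suppose that $y<y'$ and an optimal path to $y'$ starts left of $x_y$. It meets the wall of $y$, so exchanging prefixes shows that $x_y$ is also optimal for $y'$. The symmetric statement holds as well. Thus, between two walls, $F$ is attained by starting points between theirs. We always probe over that interval, so the walls are optimal and their endpoints are ordered consistently.

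First probe the two ends of $Y$, and then all its other vertices by bisection. This gives the new labels.

Next we work within each edge. A *node* consists of consecutive probed points $y_L<y_R$, with walls $\gamma_L,\gamma_R$ starting at $x_L\le x_R$. Apply the first rule that fits.

1. If $\gamma_L$ or $\gamma_R$ runs along $(y_L,y_R)$, stop.
2. If neither $y_L$ nor $y_R$ is a vertex and the two tails have the same type, output that type and stop. For a vertex origin $z$, this means its beam with weight $F(z)$, which is read off $\gamma_L$. Otherwise it means extending all rows that meet $[x_L,x_R]$ along the common sleeve.
3. If $(y_L,y_R)$ is an edgelet, pass it to Stage 2.
4. Probe the median target $y$ in $(y_L,y_R)$. If its tail does not run along the edge, report $y$ as though it were an exit. Recurse on both sides.

By Lemma 4.1, rule 1 loses no exit, and rule 4 correctly reports the probed point if it is an exit.

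In rule 2, the two tails bound a flat triangle or quadrilateral with no vertex except their common origin, if that is a vertex. For an exit $y$ between them, $\lambda_y$ cannot cross either tail. It therefore has the same type, and a non-vertex origin must lie in $[x_L,x_R]$. So $y$ is reported.

### 4.2 Searching an edgelet

Let $J=(y_L,y_R)$ reach Stage 2, and let $z_1,\dots,z_m$ be its direct vertices. Neither wall meets $J$, by rule 1. An exit $y\in J$ has *position* $i$ if $\lambda_y$ points from $y$ at $z_i$. It has position $i+\frac12$ if $\lambda_y$ points strictly between $z_i$ and $z_{i+1}$. Here $z_0$ and $z_{m+1}$ stand for the two directions along the edge.

**Lemma 4.2.** *If an exit $y\in J$ has position $i$, then the origin of $\lambda_y$ is $z_i$. If it has position $i+\frac12$, then the origin is not a vertex and the sleeve is $\sigma(J,i)$.*

*Proof.* By Lemma 4.1, each subsegment of $\lambda_y$ ending at $y$ is the only shortest path in $Q$ between its ends. So an origin that is a vertex is direct. Conversely, a segment pointing at $z_i$ meets no vertex or boundary point before $z_i$.

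Suppose the position is $i+\frac12$. Then $\lambda_y$ cuts $Q$ in two. A canonical path from $y$ to a vertex leaves in another direction, so it never returns to $\lambda_y$. Hence the two sides of $\lambda_y$ are exactly the two color classes defining $\sigma(J,i)$. By (F2), $\lambda_y$ crosses exactly the two-colored edges. ∎

Follow the walls backwards from $y_L$ and $y_R$. Let $a$ be the last index such that $\gamma_L$ points into the interior of $\Delta(z_a)$, or $0$ if there is none. Let $b$ be the first index such that $\gamma_R$ points into the interior of $\Delta(z_b)$, or $m+1$ if there is none.

The base angles of these triangles are monotone in the index, so binary search finds $a$ and $b$. We call the vertices $z_i$ with $a<i<b$ the *candidates* of $J$.

**Lemma 4.3.** *Every exit in $J$ has position strictly between $a$ and $b$.*

*Proof.* Suppose $a\ge1$. The wall $\gamma_L$ runs straight across $\Delta(z_a)$, from $y_L$ to the opposite side. If an exit $y$ had position at most $a$, then $\lambda_y$ would run from the base to the side $y_Lz_a$. It would cross the wall inside the triangle, contradicting Lemma 4.1. The argument for $b$ is symmetric. ∎

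If $a\ge b$, we stop. Otherwise we call the following procedure with $a$, $b$ and $I=[x_L,x_R]$.

**Algorithm 2: Search$(a,b,I)$.**

1. If $b=a+1$, extend all rows meeting $I$ along $\sigma(J,a)$ and return.
2. Let $i=\lfloor(a+b)/2\rfloor$. Probe $z_i$ over $I$, obtaining a point $x^*$ and a value $w$.
3. Output the beam with apex $z_i$, weight $w$, and the sleeve from $z_i$ to $J$.
4. Call Search$(a,i,I\cap\{x\le x^*\})$ and Search$(i,b,I\cap\{x\ge x^*\})$.

**Lemma 4.4.** *Algorithm 2 reports every exit in $J$.*

*Proof.* We maintain that every exit with position in $(a,b)$ has an optimal path starting in $I$. This holds initially. Given this invariant, Lemmas 4.1 and 4.2 show that step 1 reports the exits of position $a+\frac12$. They also show that an exit of position $i$ forces $w=d(z_i)$, so step 3 reports it.

Consider an exit $y$ of position less than $i$, with an optimal path $\pi$ from $x\in I$. Suppose $x>x^*$. Walk from $y$ straight to $z_i$, and then along the canonical path $\gamma$ to $x^*$. This walk starts on the right of $\pi$ and ends on the boundary arc to its left. So it meets $\pi$ again, at some point $q$.

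The point $q$ cannot be on the segment from $y$ to $z_i$. That segment is a shortest path, and it would give an optimal path to $y$ that does not end with $\lambda_y$. Hence $q\in\gamma$.

Since $x^*$ is best for $z_i$ in $I$, reaching $q$ along $\gamma$ is no worse than reaching it along $\pi$. So $x^*$ is also optimal for $y$. Positions greater than $i$ are symmetric. ∎

### 4.3 Running time

A level can have $\Omega(r)$ blocks, and there are $O(r^2)$ edgelets. We must therefore bound the work for a whole level at once.

**Lemma 4.5.** *Over all blocks of a level, Stage 1 has $\tilde O(r)$ nodes. The edgelets reaching Stage 2 have $\tilde O(r)$ candidates in total.*

*Proof.* We first check that the walls of the level ending at non-vertices satisfy the hypothesis of Lemma 3.1. Within one block, exchanging prefixes at a shared point gives an optimal path, and (F1) applies.

Tails from different blocks cannot overlap, because their arcs are edge-disjoint. Suppose they crossed. By (F3), this would be the only common point of the two walls. Their endpoints would then alternate around $\partial Q$, which is impossible for different blocks of a level.

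A node that passes rules 1 and 2 has either a vertex as an end or two different types at its ends. By Lemma 3.1, there are $O(r)$ such nodes at each of the $O(\log r)$ depths. This proves the first claim.

Next, let $z$ be a candidate of $J$. We show that its two walls avoid the interior of $\Delta=\Delta(z)$. Suppose that $\gamma_R$ enters it; the other case is symmetric. Then $\gamma_R$ contains a straight segment across $\Delta$. The wall avoids $J$, so this segment joins a point $g$ of the side $y_Rz$ to a point $h$ of the side $y_Lz$, and neither point is $z$. Also $g\ne y_R$, because $z$ is a candidate. Follow $\gamma_R$ from $y_R$.

- If it meets $g$ before $h$, replace its part up to $g$ by the side of $\Delta$. The result is a shortest path $y_R\,g\,h$, which can be shortened inside $\Delta$.
- If it meets $h$ before $g$, continue from $g$ along the side to $z$. The result is a shortest path from $y_R$ to $z$ containing $h\,g\,z$, which can be shortened inside $\Delta$.

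Both cases are impossible.

Let $\Omega(J)$ be the component of $Q\setminus(\gamma_L\cup\gamma_R)$ that contains $J$. It contains the interiors of all candidate triangles of $J$. It avoids the closed boundary arc to the left of $\gamma_L$, and the closed boundary arc to the right of $\gamma_R$.

Every other wall of the level has both ends in one of these two arcs. If it entered $\Omega(J)$, it would meet $\gamma_L$ both before and after doing so, or likewise $\gamma_R$. This contradicts (F3). So $\Omega(J)$ is a component of the complement of all walls of the level. It contains no other Stage 2 edgelet of the level, since those lie in the two arcs. Hence the regions $\Omega(J)$ are pairwise disjoint.

Join the midpoint of each $J$ to its candidates by canonical segments. This gives a simple plane graph on $\tilde O(r)$ vertices, with one edge per candidate. By Euler's formula, it has $\tilde O(r)$ edges. ∎

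**Reminder of Lemma 2.3.** *After $O(r^{4+\varepsilon})$ preprocessing, $k$ beams can be moved across $Q$ in $\tilde O(k+r)$ time, so that every leg whose start is reached has its end reached.*

*Proof.* Use Lemmas 3.2 and 3.3, and run both stages on all blocks. By Lemma 4.5, a level has $\tilde O(r)$ recursive calls, and the recursion has depth $O(\log r)$. At any one depth, the intervals of starting points have disjoint interiors. So $\tilde O(k+r)$ rows are scanned or extended in total, at $\tilde O(1)$ cost each.

Consider a leg from a reached junction $x$ to a junction $y$. They are not interior to the same edge, by (F2). So some block has $x\in X$ and $y\in Y$, and in this block $F(y)=d(y)$.

If $y$ is a vertex, it gets the correct label. Otherwise $y$ is an exit, and it is reported. If the origin of $\lambda_y$ is a vertex, the reported beam reaches $y$.

In the remaining case the origin is $x$. Any beam with a tight ray ending at $x$ must continue along the leg without a bend, by (F1). It is therefore the beam that reaches $x$. So this beam attains the envelope at $x$, and its extension is output. ∎

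## A Cutting the Surface into Disks

**Reminder of Lemma 2.2.** *The surface can be cut into disks of size $O(r)$ so that any two vertices are joined by a shortest path with $O(n/\sqrt r)$ legs.*

*Proof.* Cap each boundary component with a fan of auxiliary triangles, which have no geometry. A triangulation of constant positive genus has a noncontractible cycle with $O(\sqrt n)$ edges [9], and a shortest one can be found in $O(n\log n)$ time [13]. Cut along such a cycle and cap both sides. After $O(1)$ repetitions we have $O(1)$ spheres, in which the auxiliary triangles form $O(1)$ connected sets.

Apply the $r$-division of [11]. In linear time, it partitions the triangles into $O(n/r)$ regions, each with $O(r)$ triangles, $O(\sqrt r)$ boundary edges and $O(1)$ holes. Delete the auxiliary triangles. A *piece* is an edge-connected part of a region, with pinched vertices split so that it is a surface.

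A piece has genus zero. Each of its boundary cycles borders a different component of its complement, and that component contains a hole or a set of auxiliary triangles. So a piece has $O(1)$ boundary cycles.

Only $O(n/\sqrt r)$ boundary edges of pieces are not on $\partial S$. By (F2), a shortest path meets each of them in a connected set. Splitting the path at the ends of these sets gives $O(n/\sqrt r)$ subpaths, each within one piece.

While a piece has several boundary cycles, find a shortest path $\gamma$ in it between a closest pair of vertices on different cycles. This takes $\tilde O(r^3)$ time by Appendix B. The interior of $\gamma$ avoids the boundary. Refine the triangles that $\gamma$ crosses, and cut along it. This removes one boundary cycle and increases the size by a constant factor.

If one of our subpaths meets $\gamma$, replace the part between its first and last meetings by the corresponding part of $\gamma$. Its length is unchanged, and it now consists of at most three subpaths in the cut piece. After $O(1)$ cuts every piece is a disk, and the number of subpaths has grown by a constant factor.

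Cutting duplicates all vertices along the cut. Hence no two edges of a piece have the same endpoints, and (F2) still holds within pieces.

Finally, suppose a junction is interior to an edge that the path does not cross. By (F1), the path contains the whole edge. Move the junction forward to the end of that edge, and drop any empty legs. ∎

## B Missing Proofs

**Reminder of Lemma 3.2.** *The maps, distances, direct vertices and stored sleeves of a disk can be computed in $\tilde O(r^4)$ time.*

*Proof.* Let $t$ be a vertex or boundary point. If necessary, temporarily split a triangle to make it a vertex. Start a beam of weight zero in each triangle at $t$. Extend the beams one triangle at a time, applying Lemma 2.1 within $Q$, with source $t$, after each step. By (F2), $O(r)$ steps suffice. Set aside the beams that end on $\partial Q$, and prune them once more at the end.

This takes $\tilde O(r^2)$ time. It finds every vertex-free shortest segment from $t$ to a vertex. It also finds $O(r)$ beams that contain all such segments to boundary points, apart from those along edges. Do this first for every vertex $t$. Form the graph on the vertices whose edges are the segments found, weighted lexicographically by length and toll. Tolls are ordinary numbers of the real RAM.

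Now take any target $t$, and add its segments to this graph. Dijkstra's algorithm gives the canonical paths from $t$ to all vertices in $\tilde O(r^2)$ time. So far we have not used that $Q$ is a disk.

A canonical path from $t$ to a boundary point ends with a segment from $t$ or from a vertex. The map of $t$ is therefore the lexicographic lower envelope of $O(r^2)$ functions $w+|zx|$, each defined on an interval and having constant toll there. Computing it takes $\tilde O(r^2)$ time [18]. We compute the maps of the vertices first, since they determine the remaining targets. Direct vertices are read off these maps and sorted.

There are $O(r^3)$ sleeves to store, each of length $O(r)$. Insert them into a trie, and record the unfolding at every node. For each sleeve, also store the convex hull of the left endpoints of its edges and the convex hull of the right endpoints. A ray follows the sleeve exactly when these hulls are strictly to its left and right, respectively. Tangent queries from the apex give the new window in $O(\log r)$ time. ∎

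**Reminder of Lemma 2.4.** *First legs take $\tilde O(r)$ time, and last legs take $\tilde O(K+r^3)$ time.*

*Proof.* (a) Label each boundary vertex $v$ with $d_Q(s,v)$. For each part of the map of $s$ whose tail does not run along the boundary, output the beam of that tail, with its distance from $s$ in $Q$ as weight.

Suppose a first leg ends at a crossing $y$. The canonical path from $s$ to $y$ has the same length as the leg. By (F1), it has the same tail. So $y$ is reached.

(b) Form the rows of all $K$ beams and the labels. Legs starting at $s$, or at one of the $O(r^2)$ boundary targets, are handled by the distance tables in $\tilde O(r^3)$ time.

Any other leg starts at a crossing $x$ in an edgelet $J$. By (F1), its first segment is the only shortest path in $Q$ between its ends. So this segment leads to a direct vertex of $J$. It suffices to minimize $\mathrm{val}(x)+|xz_i|$ over $x\in\overline J$ for every $i$. The vertex-to-vertex table then finishes the computation.

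For $x<x'$ and $i<i'$, the segments $xz_{i'}$ and $x'z_i$ meet. By the triangle inequality, minimizers can thus be chosen monotone in $i$. Bisection on $i$ finds all the minima in $\tilde O(K_J+r)$ time, where $K_J$ is the number of rows meeting $\overline J$. Summing over the $O(r^2)$ edgelets gives $\tilde O(K+r^3)$. ∎
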